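\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{examples}[Thm]{Examples}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\qed}{\hfill$\Box$\vskip.2cm}

\begin{document}

\title{Finite state sums\\ and exotic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that no finite state sum distinguishes two smooth structures on a closed oriented four-manifold. The weights may lie in any field, and the only hypothesis on them is that the total sum does not depend on the triangulation. Semisimplicity is a consequence of this hypothesis. With countably many labels, by contrast, every invariant is a state sum.
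\end{abstract}

\section{Introduction}

A state sum attaches a number to a triangulated manifold. The simplices are labelled from a finite list, each labelled simplex contributes a weight, and the product of the weights is summed over all labellings. In three dimensions suitable monoidal categories provide weights for which the answer is independent of the triangulation \cite{TV}. In four dimensions such a number is an invariant of the smooth structure, because the piecewise linear and smooth classifications agree there. Crane and Frenkel \cite{CF} proposed this as a route to a combinatorial version of Donaldson's invariants.

Four-dimensional state sums have been built from categorical groups \cite{Y}, ribbon categories \cite{CKY} and monoidal 2-categories \cite{M,Cui,DR}. The question behind this work is whether some choice of weights can distinguish two smooth structures on a closed oriented four-manifold. Barrett and Mackaay \cite{BM} expected that new kinds of monoidal 2-category would be needed, and constructed the representations of a categorical group as candidates. These turned out not to be semisimple, and they left open whether such data could serve in a state sum.

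The known obstructions concern topological field theories with an extra property. Unitary theories cannot distinguish homotopy equivalent simply connected four-manifolds \cite{FKNSWW}. The closest result to ours is Reutter's theorem \cite{Re} that a semisimple theory, and in particular one that extends to surfaces, sees only the stable diffeomorphism class; see also \cite{RSP}. To apply it to a state sum one must first construct such a theory. Non-semisimple data and positive characteristic have been investigated as ways round it \cite{CGHP,DH}. There are also positive results. Ren and Willis \cite{RW} detect exotic manifolds with boundary by skein lasagna modules, which come from a monoidal 2-category but are not finite sums. H\"ohn \cite{H} has recently separated a closed exotic pair by a finite state sum, using time-reversal data which define it on non-orientable manifolds as well.

In this paper we show that the answer to the question is no. Over any field, a finite state sum which is independent of the triangulation takes the same value on stably diffeomorphic closed four-manifolds, and therefore on homeomorphic oriented ones (theorem~\ref{main} and corollary~\ref{homeo}). We do not assume that the weights come from a category, that they satisfy identities for the Pachner moves, or that they define a field theory. The definitions are in section 2 and the basic formula is in section 3. Section 4 contains the main theorem, a quantitative form of it, and an example. In section 5 we prove that the two algebras which appear in Reutter's hypothesis are automatically semisimple when they are formed from a state sum. Section 6 uses a different argument to treat sums which are invariant only in the presence of one chosen boundary condition, in characteristic zero or over a prime field. In section 7 we show that finiteness cannot be dropped, and discuss the sums that fall outside our definition, such as those whose weights depend on the whole link of a simplex.

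The idea is to evaluate the state sum on the cyclic covers of a manifold branched along an unknotted torus. The $r$-fold cover is stabilised $r-1$ times, so for large $r$ it has forgotten the smooth structure. On the other hand its state sum is a linear combination of $r$-th powers, so the values for large $r$ determine the value for $r=1$. Expressing a branched cover through powers of a transfer matrix is the replica method of statistical mechanics \cite{CC}, and was used for quantum invariants of three-manifolds by Gilmer \cite{Gi}. The argument of section 6 adapts the connection matrices of \cite{FLS,Sz}.

\section{State sums}
\label{statesums}

Throughout, $k$ is a field. Manifolds are compact and piecewise linear. They are oriented, and equivalences preserve orientation, unless the contrary is stated. For four-manifolds we say diffeomorphic in place of piecewise linearly homeomorphic.

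A {\em triangulation} is a combinatorial triangulation by a simplicial complex, together with a total order on the vertices. The order identifies each $d$-simplex with the standard simplex $\Delta^d$. It also gives each 4-simplex $s$ a sign $\epsilon(s)$, by comparison with the orientation. Only the order within each simplex is used. It is therefore enough to give each vertex a {\em type} in a totally ordered set, in such a way that the vertices of any simplex have distinct types; ties can then be broken arbitrarily. We use the standard fact that a triangulation of the boundary of a manifold extends to the whole manifold, with the boundary as a full subcomplex.

\begin{Def}
\label{model}
A {\em finite model} over $k$ consists of:
\begin{enumerate}
\item Finite sets $L_0,L_1,L_2$. A {\em labelling} of a complex assigns an element of $L_d$ to each $d$-simplex, for $d\le 2$.
\item A scalar $w_d(\ell)\in k$, for each $d\le 2$ and each labelling $\ell$ of $\Delta^d$.
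\item A finite-dimensional $\bbZ/2$-graded vector space $V(\ell)$ with an even, graded-symmetric bilinear form, for each labelling $\ell$ of $\Delta^3$.
\item An even vector $A^\epsilon(\ell)\in V(\ell_0)\otimes\cdots\otimes V(\ell_4)$, for each sign $\epsilon$ and each labelling $\ell$ of $\Delta^4$. Here $\ell_i$ is the restriction of $\ell$ to the $i$-th face.
\end{enumerate}
The {\em size} of the model is the largest of the numbers $|L_d|$ and $\dim V(\ell)$.
\end{Def}

Let $T$ be a triangulation of a closed four-manifold and $\ell$ a labelling of $T$. Each tetrahedron is a face of two 4-simplices, so its vector space occurs twice in the tensor product of the vectors $A^{\epsilon(s)}(\ell|_s)$. Pairing the two copies, for every tetrahedron, gives a scalar which we call the contraction. Factors are moved past one another with the usual rule of signs. The conditions on parity and symmetry make the result independent of the order of the factors.

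\begin{Def}
The {\em state sum} of $T$ is
$$Z(T)=\sum_\ell\ \prod_{\dim s\le2}w_{\dim s}(\ell|_s)\ \cdot\
\mathrm{contraction}\Bigl(\bigotimes_{\dim s=4}A^{\epsilon(s)}(\ell|_s)\Bigr).$$
The model is {\em topological} if $Z(T)$ depends only on the diffeomorphism class of the closed manifold $M$ triangulated by $T$. We then write $Z(M)$.
\end{Def}

If $A^+=A^-$, the sum makes sense without an orientation. We call the model {\em unoriented} if in addition $Z(T)$ is a diffeomorphism invariant of all closed four-manifolds, orientable or not.

Admissibility conditions on the labels are imposed by zero weights. Normalising factors which are exponential in the numbers of simplices can be absorbed into the data. If a tetrahedron carries a vector space on one side and its dual on the other, we take $V$ to be their direct sum. The grading allows Grassmann variables on the tetrahedra. The trace of a product of matrices taken around a triangle is also allowed, since the matrix indices can be included in $V$.

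\begin{examples}
\label{exs}
\rm
\begin{enumerate}
\item For $u\ne0$, the weight $u^{(-1)^d}$ on each $d$-simplex gives $Z(M)=u^{\chi(M)}$.
\item Let $\partial\colon E\to G$ be a finite crossed module, that is, a finite categorical group. Yetter's model \cite{Y} has $L_1=G$ and $L_2=E$. It counts the flat labellings, with $w_0=|E|/|G|$ and $w_1=1/|E|$.
\item Take $G=1$ and $E=\bbZ/2$ in the previous example, so that the flat labellings are the 2-cocycles $b$, and insert $A^\pm=(-1)^{b(012)b(234)}$. For simply connected $M$ this gives
$$Z(M)=2\sum_{b\in H^2(M;\bbZ/2)}(-1)^{b\cdot b},$$
which is non-zero exactly when the intersection form is even.
\item The state sums of \cite{CKY,M,Cui,DR} are finite models. For quantum $SU(2)$ the Crane--Yetter sum is $u^{\chi(M)}v^{\sigma(M)}$, where $\sigma$ is the signature and $v$ is a root of unity whose order can be made arbitrarily large \cite{CKY,Ro}.
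\item Take any monoidal bicategory with finite-dimensional spaces of 2-morphisms, such as that of \cite{BM}. Label edges by finitely many objects and triangles by finitely many 1-morphisms, and let $V$ be formed from spaces of 2-morphisms. Every choice of the remaining data gives a finite model, which may or may not be topological.
\end{enumerate}
\end{examples}

For a 3-dimensional complex $K$ with a labelling $y$, we write $V(K,y)$ for the tensor product of the spaces $V(y|_t)$ over the tetrahedra $t$ of $K$. It carries the product of their bilinear forms.

\section{Cyclic covers}
\label{covers}

In this section the model need not be topological.

\begin{Def}
A sequence $(z_r)_{r\ge1}$ in $k$ is {\em exponential}, of {\em length at most $n$}, if
$$z_r=c_1\lambda_1^r+\cdots+c_n\lambda_n^r\qquad\mbox{for all } r\ge1,$$
where the $c_i$ and $\lambda_i$ lie in an algebraic closure of $k$.
\end{Def}

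\begin{Lem}
\label{vander}
If an exponential sequence of length at most $n$ vanishes for $n$ consecutive values of $r$, then it vanishes for all $r\ge1$.
\end{Lem}

\noindent{\bf Proof} The terms with $\lambda_i=0$ can be omitted, and the terms with equal $\lambda_i$ combined. Suppose that $n'$ terms remain. For $n'$ consecutive values of $r$, the matrix $(\lambda_i^r)$ is the product of an invertible Vandermonde matrix and an invertible diagonal matrix. So the remaining coefficients are all zero.\qed

Let $M$ be a closed four-manifold. Let $S\subset M$ be a compact, locally flat, co-oriented 3-dimensional submanifold with boundary $B$. Cutting $M$ along $S$ gives a manifold $W$, whose boundary consists of two copies $S_-$ and $S_+$ of $S$ joined along $B$. Take $r$ copies of $W$, indexed by $\bbZ/r$, and glue $S_+$ in each copy to $S_-$ in the next. The result $M_r$ is the $r$-fold cyclic cover of $M$ branched along $B$, and $M_1=M$. We call the copies of $W$ the {\em sheets}. All the sheets share a single copy of $B$.

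Triangulate $M$ with $S$ and $B$ as subcomplexes. This lifts to a decomposition of $M_r$ into cells, each of which projects homeomorphically onto a simplex of $M$. Let $T_r$ be its barycentric subdivision. This is a simplicial complex, and we give the barycentre of a $d$-cell the type $d$. Then all the sheets, for all $r$, carry the same triangulation with the same types and signs. Let $|S|$ be the number of simplices of $S$ in $T_1$.

\begin{Thm}
\label{replica}
For a finite model of size $q$, the sequence $Z(T_r)$ is exponential, of length at most $q^{|S|}$.
\end{Thm}

\noindent{\bf Proof} Fix a labelling $x$ of $B$, and let $w(x)$ be the product of the weights of the simplices of $B$. Put
$$E_x=\bigoplus_y V(S,y),$$
where $y$ runs over the labellings of $S$ which extend $x$. We give $E_x$ a bilinear form $\beta$ for which the summands are orthogonal. On the summand $V(S,y)$ it is the product form, multiplied by the weights of the simplices of dimension at most two which lie in $S$ but not in $B$.

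Now consider a labelling of one sheet $W$ which extends $x$. Contract the vectors of its 4-simplices along the tetrahedra which are not in $\partial W$. Multiply by the weights of the simplices of dimension at most two which are not in $\partial W$. Summing over all such labellings gives an even vector
$$a_x=\sum a'\otimes a''\in E_x\otimes E_x,$$
whose two factors belong to $S_-$ and $S_+$. Define an even operator on $E_x$ by
$$K_x(v)=\sum\beta(v,a')\,a''.$$

A labelling of $T_r$ consists of a labelling $x$ of $B$ and a labelling of each sheet extending $x$, such that consecutive sheets agree on their common copy of $S$. The weights on $B$ occur once. Those on the $r$ copies of $S\setminus B$ are supplied by $\beta$, and all the others by $a_x$. So the contribution of $x$ is $w(x)$ times the cyclic contraction of $r$ copies of $a_x$ by $\beta$. This contraction is the supertrace of $K_x^r$, the sign arising when the last factor is moved to the front. Hence
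\begin{equation}
\label{trace}
Z(T_r)=\sum_x w(x)\,\str\bigl(K_x^r\bigr)\qquad\mbox{for all } r\ge1.
\end{equation}
The supertrace is the sum of the $r$-th powers of the eigenvalues of $K_x$ on the even part of $E_x$, minus the corresponding sum on the odd part. The total number of eigenvalues is $\sum_x\dim E_x\le q^{|S|}$.\qed

The point of (\ref{trace}) is that it holds down to $r=1$. A nilpotent part of $K_x$ contributes nothing to any of the traces, not even the first.

\begin{Rem}
\label{background}
\rm The data of a model may also be allowed to depend on a {\em background}. This is a further labelling, by sets of any size, which is prescribed and not summed over; an integral cocycle is an example. The theorem holds with the same proof if $T_r$ is given the background pulled back from $T_1$.
\end{Rem}

\section{Stable diffeomorphism}
\label{stable}

Two connected four-manifolds $M$ and $M'$ are {\em stably diffeomorphic} if
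\begin{equation}
\label{stab}
M\,\#\,g(S^2\times S^2)\cong M'\,\#\,g(S^2\times S^2)
\end{equation}
for some $g\ge0$. Here $gX$ denotes the connected sum of $g$ copies of $X$, and the same $g$ appears on both sides.

We apply section~\ref{covers} to a solid torus in $M$. Write
$$S^4=\partial(B^2\times B^3)=(S^1\times B^3)\cup(B^2\times S^2),$$
and identify $M$ with $M\#S^4$, the sum being made in the interior of $B^2\times S^2$. Let $D$ be a standard 2-disc in the interior of $B^3$, and put
\begin{equation}
\label{torus}
S=S^1\times D,\qquad B=S^1\times\partial D.
\end{equation}

\begin{Lem}
\label{cover}
For this choice of $S$, we have $M_r\cong rM\,\#\,(r-1)(S^2\times S^2)$.
\end{Lem}

\noindent{\bf Proof} The $r$-fold cyclic cover of $S^3$ branched along the unknot $\partial D$ is $S^3$. Regard $B^3$ as the complement of an open ball in $S^3$. This ball misses $D$, so it has $r$ disjoint lifts. The branched cover of $B^3$ is therefore the manifold $H_r$ obtained by removing $r$ open balls from $S^3$.

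It follows that $M_r$ is the union of $S^1\times H_r$ and $r$ copies of $(B^2\times S^2)\#M$. So it is the connected sum of $rM$ with
$$(S^1\times H_r)\cup(B^2\times\partial H_r)=\partial(B^2\times H_r).$$
Now $H_r$ is a boundary sum of $r-1$ copies of $S^2\times[0,1]$. Hence $B^2\times H_r$ is a boundary sum of $r-1$ copies of $S^2\times B^3$, and its boundary is $(r-1)(S^2\times S^2)$.\qed

\begin{Thm}
\label{main}
Let $Z$ be the state sum of a topological finite model over any field. If $M$ and $M'$ are stably diffeomorphic closed connected four-manifolds, then $Z(M)=Z(M')$. For an unoriented model this also holds for non-orientable manifolds.
\end{Thm}

\noindent{\bf Proof} Choose $g$ as in (\ref{stab}) and let $r>g$. By lemma~\ref{cover}, the manifold $M_r$ has at least $g$ summands $S^2\times S^2$. So (\ref{stab}) allows us to exchange its summands $M$ for $M'$, one at a time. This gives
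\begin{equation}
\label{large}
M_r\cong M'_r\qquad\mbox{for all } r>g.
\end{equation}
The sequence $z_r=Z(M_r)-Z(M'_r)$ is exponential by theorem~\ref{replica}, and vanishes for $r>g$ by (\ref{large}). Lemma~\ref{vander} gives $z_1=0$, which is the claim. If $A^+=A^-$, no orientation of $M$ is used in the argument.\qed

We combine this with a theorem of Gompf \cite{Go}: two closed connected oriented smooth four-manifolds related by an orientation-preserving homeomorphism are stably diffeomorphic.

\begin{Cor}
\label{homeo}
(a) A topological finite model over any field takes the same value on homeomorphic closed oriented four-manifolds.

(b) Two closed simply connected oriented smooth four-manifolds have the same value in every topological finite model over $\bbC$ if and only if they are homeomorphic.

(c) If an unoriented finite model distinguishes two homeomorphic closed connected four-manifolds, then they are non-orientable and are not stably diffeomorphic.
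\end{Cor}

\noindent{\bf Proof} The state sum is multiplicative under disjoint union. So (a) and (c) follow from theorem~\ref{main} and Gompf's theorem, and (a) gives one half of (b).

For the other half, the first, third and fourth models in examples~\ref{exs} determine the rank, parity and signature of the intersection form. These determine the form itself. In the indefinite case this is the classification of unimodular forms, and in the definite case it is Donaldson's diagonalisation theorem \cite{Do}. Freedman's theorem \cite{F} then provides a homeomorphism.\qed

In particular, no finite state sum distinguishes a homotopy 4-sphere from $S^4$.

One might try to escape the theorem by letting the model grow with the triangulation. The same proof shows that it would have to grow at least polynomially.

\begin{Thm}
\label{growth}
There is an absolute constant $\delta>0$ with the following property. Let $I$ be a $k$-valued invariant which distinguishes two stably diffeomorphic closed connected four-manifolds. Then there is a $c>0$ such that, for all large $N$, a finite model which computes $I$ on all triangulations with at most $N$ four-simplices has size at least $cN^\delta$.
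\end{Thm}

\noindent{\bf Proof} Let $M$ and $M'$ be the two manifolds, with $g$ as in (\ref{stab}). Triangulate $S^1\times B^3$ once and for all, with $S$ and $B$ as subcomplexes, and extend this to $M$ and to $M'$. Then $|S|$ is an absolute constant. The triangulations $T_r$ and $T'_r$ of the covers have at most $rN_0$ four-simplices, for some $N_0$.

For a model of size $q$, the sequence $z_r=Z(T_r)-Z(T'_r)$ has length at most $n=2q^{|S|}$. Suppose that $(g+n)N_0\le N$. Then $z_r=I(M_r)-I(M'_r)$ for $1\le r\le g+n$. By (\ref{large}) this vanishes for $g<r\le g+n$, so $z_1=0$ by lemma~\ref{vander}. This contradicts the choice of $M$ and $M'$. Hence $2q^{|S|}>N/N_0-g$, and we can take $\delta=1/|S|$.\qed

\subsection{Example}

We illustrate the argument with the categorical group $\G(2,3)$ of \cite{BM}. Its crossed module has $G=\bbZ/2$ acting on $E=\bbZ/3$ by inversion, and $\partial$ is trivial.

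Let $M$ be simply connected, with second Betti number $b$, and suppose that the triangulation has $n_0$ vertices and $n_1$ edges. There are $2^{n_0-1}$ flat labellings of the edges. Each of them extends to the triangles in $3^{b+n_1-n_0+1}$ ways, this being the number of 2-cocycles with values in $\bbZ/3$. Yetter's weights contribute $2^{-n_0}3^{n_0-n_1}$, so
$$Z(M)=\tfrac12\,3^{b+1}.$$
The cover $M_r$ has second Betti number $rb+2(r-1)$. Therefore
$$Z(M_r)=\tfrac16\,\bigl(3^{b+2}\bigr)^r,$$
which is an exponential sequence, as it must be.

The integer $\frac23Z(M)=3^b$ can be reduced modulo $3$. On the covers of $S^4$ the reduction gives the sequence $1,0,0,\ldots$, which is not exponential. So no finite model in characteristic $3$ computes it. The weight $w_1=1/3$, which has no reduction, cannot be replaced by any other finite choice of labels and weights.

The Seiberg--Witten invariant behaves in the same way. It is $\pm1$ for the spin structure on the $K3$ surface, and it vanishes on a connected sum of two manifolds with $b_2^+>0$ \cite{Wi}. On the covers of $K3$ its square is therefore $1,0,0,\ldots$. By remark~\ref{background}, no finite model computes this square, in any characteristic, even if a cocycle representing the first Chern class is supplied as a background.

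\section{Semisimplicity}
\label{semisimple}

In this section we fix a topological finite model and study the vector spaces given by the universal construction \cite{BHMV}.

\begin{Def}
Let $Y$ be a closed three-manifold. Take the $k$-linear combinations $a$ of four-manifolds with boundary $Y$. The space $\cV(Y)$ is their quotient by those $a$ for which $Z(a\cup_YX')=0$ for every four-manifold $X'$ with boundary $-Y$.
\end{Def}

This space is finite-dimensional. Indeed, once $Y$ is triangulated, the pairing factors through the finite-dimensional space $\bigoplus_yV(Y,y)$.

Now let $Y=S^d\times F$, where $1\le d\le3$ and $F$ is a closed manifold of dimension $3-d$. Remove two open balls from $B^{d+1}$ and multiply by $F$. Gluing $a$ and $b$ into the two holes defines a product $ab$, which makes $\cV(Y)$ a commutative algebra with unit $B^{d+1}\times F$. Let $\tau(a)$ be the value of $Z$ on $a$ closed up with $B^{d+1}\times F$.

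A reflection of $S^d$ turns any $X'$ with boundary $-Y$ into a manifold $b$ with boundary $Y$, and then $Z(a\cup_YX')=\tau(ab)$. So the form $(a,b)\mapsto\tau(ab)$ is non-degenerate.

\begin{Thm}
\label{reduced}
The algebra $\cV(S^d\times F)$ is semisimple. In particular this holds for $\cV(S^3)$ and $\cV(S^2\times S^1)$.
\end{Thm}

\noindent{\bf Proof} We first show that $\tau(a^r)$ is an exponential sequence, for any element $a=\sum_jc_jX_j$.

Take $M=S^{d+1}\times F$ and $S=B^d\times F$, where $B^d\subset S^{d+1}$ is a standard disc. Choose a ball $U\subset S^{d+1}$ disjoint from this disc. The cover $M_r$ is again $S^{d+1}\times F$, and it contains one copy of $U\times F$ in each sheet. Replacing these copies by $X_{j_1},\ldots,X_{j_r}$ gives a closed manifold whose state sum is $\tau(X_{j_1}\cdots X_{j_r})$.

Choose the triangulation of section~\ref{covers} so that $U\times F$ is a subcomplex. Extend the triangulation of its boundary over each $X_j$, with the boundary as a full subcomplex, and give the new vertices larger types than the old ones. Let $K_{x,j}$ be the operator of a sheet in which $U\times F$ has been replaced by $X_j$. The proof of (\ref{trace}) gives
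$$\tau(X_{j_1}\cdots X_{j_r})=\sum_xw(x)\,\str\bigl(K_{x,j_r}\cdots K_{x,j_1}\bigr).$$
By linearity,
$$\tau(a^r)=\sum_xw(x)\,\str\Bigl(\Bigl(\sum_jc_jK_{x,j}\Bigr)^r\Bigr),$$
which is exponential.

If $a$ is nilpotent, lemma~\ref{vander} now gives $\tau(a)=0$. Since $ab$ is then nilpotent for every $b$, we have $\tau(ab)=0$ for every $b$, and so $a=0$. A finite-dimensional commutative algebra without non-zero nilpotents is a product of fields.\qed

The algebras of $S^3$ and $S^2\times S^1$ are the ones whose semisimplicity is assumed in \cite{Re}. So if non-semisimple data, such as those of \cite{BM}, give a topological finite model, then the resulting invariant is nevertheless semisimple in this sense.

\section{Boundary conditions}
\label{boundary}

Invariants from non-semisimple data are often obtained by treating one ball differently from the rest of the manifold, so as to avoid a vanishing trace. The proof of theorem~\ref{main} does not apply to these, because the branched cover would contain $r$ special balls. In this section we give an argument which modifies the manifold only inside one ordinary ball.

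Fix a finite model, not necessarily topological, and a triangulated closed three-manifold $Y$. Let $T$ be a triangulation of a four-manifold $X$ which restricts to the given triangulation of $\partial X=Y$. Form the state sum as before, but omit the weights on $Y$ and leave its tetrahedra uncontracted. This gives an even vector
$$Z(T)\in E(Y)=\bigoplus_yV(Y,y).$$

\begin{Def}
A {\em topological boundary condition} is a linear functional $\phi$ on $E(Y)$ such that, for connected $X$, the number $\phi(Z(T))$ depends only on the diffeomorphism class of $X$ relative to $Y$. We write $\phi(X)$ for this number.
\end{Def}

We may assume that $\phi$ is even. For $Y=S^3$, a topological boundary condition gives an invariant of closed connected manifolds in which one ball carries an arbitrary weight.

\begin{Thm}
\label{relative}
Suppose that $k$ has characteristic zero, or that it has characteristic $p$ and the scalars $w_d(\ell)$ lie in $\bbF_p$. Let $\phi$ be a topological boundary condition. If the connected manifolds $X$ and $X'$ are stably diffeomorphic relative to $Y$, then $\phi(X)=\phi(X')$.
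\end{Thm}

For example, two contractible manifolds with the same boundary are $h$-cobordant relative to the boundary, and hence stably diffeomorphic relative to it \cite{Q}. So $\phi$ does not detect a cork twist.

The proof needs two lemmas. Let $B\subset X$ be the torus (\ref{torus}). It has a neighbourhood $B\times B^2$, where $\partial D$ is framed by the disc $D$. For a closed connected surface $\Sigma$, let $\Sigma^\circ$ be the complement of an open disc. Define $X(\Sigma)$ by replacing $B\times B^2$ with $B\times\Sigma^\circ$.

\begin{Lem}
\label{genus}
If $\Sigma$ has genus $g$, then $X(\Sigma)\cong X\,\#\,2g(S^1\times S^3)\,\#\,2g(S^2\times S^2)$, relative to $Y$.
\end{Lem}

\noindent{\bf Proof} The operation is the product of $S^1$ with the corresponding operation on the unknot $\partial D\subset S^3$. The exterior of this unknot is $D\times\partial B^2$, so the operation turns $S^3$ into
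$$(D\times\partial\Sigma^\circ)\cup(\partial D\times\Sigma^\circ)=\partial(D\times\Sigma^\circ)\cong 2g(S^1\times S^2).$$
Let $H$ be this manifold with an open ball removed. As in lemma~\ref{cover}, $X(\Sigma)$ is the connected sum of $X$ with $\partial(B^2\times H)$.

The manifold $H$ is a boundary sum of $2g$ pieces, each consisting of $S^2\times[0,1]$ with a 1-handle attached. So $B^2\times H$ is a boundary sum of $2g$ copies of $S^2\times B^3$ and $2g$ copies of $S^1\times B^4$.\qed

Next let $\Pi$ be a polygon with sides $e_1,\ldots,e_m$ in cyclic order, each parametrised by $[0,1]$ in the direction of this order. Let $\Pi'$ be a second copy with the opposite orientation. For a permutation $\pi$, glue each side $e_i$ to $e'_{\pi(i)}$, preserving the parameter. This gives a closed connected oriented surface $\Sigma_\pi$. We call the images of the corners of the polygons its {\em nodes}.

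\begin{Lem}
\label{sphere}
If $\pi(m)=m$, then $\Sigma_\pi$ is a sphere if and only if $\pi$ is the identity.
\end{Lem}

\noindent{\bf Proof} If there are $v$ nodes, then $\chi(\Sigma_\pi)=v-m+2$. Every node contains at least one corner of each polygon. So $\Sigma_\pi$ is a sphere exactly when every node contains just one corner of each. The corner between $e_i$ and $e_{i+1}$ is identified with the end of $e'_{\pi(i)}$ and with the beginning of $e'_{\pi(i+1)}$. The condition is therefore that $\pi(i+1)=\pi(i)+1$ modulo $m$ for all $i$.\qed

\noindent{\bf Proof of theorem~\ref{relative}} For a surface $\Sigma$ of genus $g$, put
$$f(g)=\phi(X(\Sigma))-\phi(X'(\Sigma)).$$
By lemma~\ref{genus}, $f(g)=0$ for large $g$. Suppose that $f(0)\ne0$. Take the largest genus for which $f$ is non-zero, and replace $X$ and $X'$ by the corresponding $X(\Sigma)$ and $X'(\Sigma)$. By lemma~\ref{genus} again, we may then assume that
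\begin{equation}
\label{delta}
f(0)\ne0,\qquad f(g)=0\quad\mbox{for } g>0.
\end{equation}
We derive a contradiction in four steps.

(a) {\em Reduction to positive characteristic.} Suppose that $k$ has characteristic zero. Choose homogeneous bases of the spaces $V(\ell)$. Let $\Lambda\subset k$ be the ring generated by $f(0)^{-1}$ and the finitely many coefficients of the model and of $\phi$.

By the Nullstellensatz, $\Lambda$ maps to a number field. Its image lies in $\bbZ[\theta,1/n]$ for some algebraic integer $\theta$ and some $n\ge1$. The minimal polynomial of $\theta$ has a root modulo infinitely many primes, so there is a homomorphism $\Lambda\to\bbF_p$ for some $p$. Applying it to the coefficients preserves independence of the triangulation, and it preserves (\ref{delta}). So in all cases we may assume that $k$ has characteristic $p$ and that the $w_d(\ell)$ lie in $\bbF_p$.

(b) {\em Triangulations.} Divide $\Pi$ and $\Pi'$ into $m$ triangles each, by joining the centre to the corners, and subdivide barycentrically twice. For every $\pi$ this gives a simplicial triangulation of $\Sigma_\pi$. We assign types by dimension in the second subdivision. Each side is divided into four edges, whose vertices have types $0,1,0,1,0$.

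Fix a triangulation of the torus $B$. Give $B\times\Sigma_\pi$ the standard product triangulation. Its simplices are the chains, for the product order, in the vertex set of a product of two simplices. The type of a vertex is the pair of the types of its coordinates, ordered lexicographically. The part lying over any side is a copy of one triangulated manifold
$$J=B\times[0,1],$$
which does not depend on $m$ or $\pi$.

Choose a triangle $t$ of $\Pi$ disjoint from $\partial\Pi$. Remove $B\times\operatorname{int}t$ and glue in the exterior of $B$ in $X$. Triangulate this exterior so as to extend the triangulations of $Y$ and $B\times\partial t$, with its boundary as a full subcomplex. Put the vertices of $Y$ first in the order and the new interior vertices last. This triangulates $X(\Sigma_\pi)$, and the same construction triangulates $X'(\Sigma_\pi)$. The two pieces associated with $\Pi$ and $\Pi'$ do not depend on $\pi$; only the gluing does.

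(c) {\em Factorisation.} Over each node lies a copy of $B$. The number of nodes depends on $\pi$, so the weights on these tori need care. For a labelling $x$ of $B$, represent the product of weights $w(x)\in\bbF_p$ by an integer $n(x)$ with $0\le n(x)<p$. Put
$$C=\{(x,j): 1\le j\le n(x)\}.$$
Summing over the labellings of such a torus with weight $w(x)$ is the same as summing over $C$ with weight $1$.

Define a {\em state} of $J$ to be a labelling $y$ of $J$, together with a lift to $C$ of its restriction to each of the two ends. Put
$$P=\bigoplus_{\mathrm{states}}V(J,y).$$
We make the summands orthogonal. On each summand we take the product form, multiplied by the weights of the simplices of dimension at most two which do not lie in the ends of $J$. The space $P$ does not depend on $m$. Write $\langle\ ,\ \rangle$ for the induced form on $P^{\otimes m}$. The symmetric group acts on $P^{\otimes m}$, with the rule of signs, and preserves this form.

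Consider the piece associated with $\Pi$, including the exterior of $B$ in $X$. Sum over its labellings and over a lift to $C$ at each of its $m$ corners. Include the weights and contractions for the simplices which lie neither over $\partial\Pi$ nor in $Y$, and apply $\phi$. This gives a vector $a_X\in P^{\otimes m}$, whose $i$-th factor belongs to $e_i$. The piece associated with $\Pi'$ gives a vector $b\in P^{\otimes m}$ in the same way.

To choose an element of $C$ at each node is the same as to choose one at each corner of $\Pi$ and of $\Pi'$, so that the choices agree at both ends of every glued pair of sides. The form on $P$ imposes exactly this agreement, together with agreement of the remaining labels over the sides. Therefore
$$\phi(X(\Sigma_\pi))=\langle\pi a_X,b\rangle,$$
and likewise for $X'$.

(d) {\em Counting dimensions.} Put $a=a_X-a_{X'}$, and let $\rho$ and $\rho'$ be permutations which fix $m$. By lemma~\ref{sphere} and (\ref{delta}),
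$$\langle\rho a,\rho'b\rangle=\langle\rho'^{-1}\rho\,a,b\rangle=
\begin{cases}f(0)&\mbox{if }\rho=\rho',\\0&\mbox{otherwise.}\end{cases}$$
So the vectors $\rho a$ are linearly independent, and
$$(m-1)!\le(\dim P)^m.$$
This is false for large $m$.\qed

\begin{Rem}
\rm We have not proved theorem~\ref{relative} in characteristic $p$ for arbitrary $w_d$. The conclusion does hold over any field if the vector $Z(T)$ is itself invariant relative to the boundary, for every boundary. In that case the proof of theorem~\ref{main} applies, with $\phi$ placed on the copy of $Y$ in each sheet.
\end{Rem}

\section{Concluding remarks}

The state sums associated with categorical Lie groups in \cite{BM,BF} have infinitely many labels. It is natural to ask whether theorem~\ref{main} extends to infinite models under the sole assumption that the sums converge. It does not, even if every sum has only finitely many non-zero terms.

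\begin{Lem}
Let $I$ be any complex-valued invariant of closed connected four-manifolds. There is a model, with $L_0$ countable and otherwise as in definition~\ref{model}, such that for each closed connected triangulated $M$ the state sum has finitely many non-zero terms and equals $I(M)$.
\end{Lem}

\noindent{\bf Proof} Choose a representative $R$ of each isomorphism class of triangulations of closed connected four-manifolds. Here isomorphisms preserve the orientation and the order within each simplex. Choose a 4-simplex $s_R$ in each $R$, and a number $c_R$ to be determined.

Let $L_0$ be the disjoint union of the vertex sets of the $R$. Let $L_1$ and $L_2$ have one element, and take $w_d=1$ and $V=\bbC$ with its standard form. Put $A^\epsilon(v_0,\ldots,v_4)=0$ unless the $v_i$ are, in increasing order, the vertices of a 4-simplex $s$ of some $R$ with $\epsilon(s)=\epsilon$. In that case let the value be $c_R$ if $s=s_R$, and $1$ otherwise.

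A non-zero term in the state sum of a connected $T$ comes from a simplicial map $T\to R$ which preserves the order and orientation of every 4-simplex. If its degree is $n$, then every 4-simplex of $R$ has exactly $n$ preimages, and the term is $c_R^n$. In particular $R$ has no more 4-simplices than $T$, so there are finitely many such maps.

The condition on orientations shows that adjacent 4-simplices are sent to adjacent 4-simplices. A closed combinatorial manifold is determined by its 4-simplices and the pairing of their faces, so a map of degree one is an isomorphism. Hence $Z(R)$ is the sum of $|\Aut R|\,c_R$ and a polynomial in the numbers $c_{R'}$ for which $R'$ has fewer 4-simplices than $R$. The equations $Z(R)=I(R)$ can now be solved by induction.\qed

Thus finiteness, rather than semisimplicity, is what prevents a state sum from seeing smooth structure. Theorem~\ref{growth} gives a lower bound on how far from finite a successful model must be.

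Two other features of section~\ref{statesums} are used in the proofs. The sum must be invariant on all triangulations, including those in which a triangle lies in many 4-simplices. Also, each weight depends only on one simplex and its faces. Our results do not cover sums restricted to special triangulations, or weights which depend on the whole link of a simplex. Nor do they cover models in which a product taken around a triangle is evaluated by a functional that is not a linear combination of traces. Functionals of this kind occur in Kuperberg's invariants of framed three-manifolds \cite{Ku}. They can be non-zero on nilpotent elements, so the analogue of (\ref{trace}) need not be an exponential sequence. A finite combinatorial formula for gauge-theoretic invariants would have to leave our definition in some such way.

Over an arbitrary commutative ring, with the $V(\ell)$ free of finite rank, theorem~\ref{main} shows that $Z(M)-Z(M')$ is nilpotent, since it vanishes under every homomorphism to a field. Theorems~\ref{replica} and~\ref{reduced} hold with the same proofs in every dimension $n\ge2$, the labels being placed on the simplices of dimension at most $n-2$. For surfaces, the semisimplicity of lattice theories was derived from the Pachner identities in \cite{FHK}; here it follows from invariance of the total sum alone.

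Finally, one can ask for a converse to theorem~\ref{main}. Corollary~\ref{homeo} provides it for simply connected manifolds. For finite fundamental groups, Reutter and Schommer-Pries \cite{RSP} construct semisimple field theories which detect the stable diffeomorphism class. We have not determined whether all of these can be written as finite models.

\end{document}
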